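\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[Unbounded entire solutions of semilinear equations]{A Liouville theorem and Modica's estimate for unbounded entire solutions of semilinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider unbounded solutions of
\[
\Delta u=W'(u)\quad\text{in }\R^n .
\]
When $W$ is periodic, as for the sine-Gordon equation, we prove that every unbounded solution with $u=o(|x|^2)$ is one-dimensional. This holds in all dimensions, with no minimality, stability or monotonicity assumption, and the growth condition is optimal. In particular, the Liouville theorem of Moser and Struwe on solutions of linear growth extends to these equations.

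The result follows from a rigidity theorem valid for every $C^2$ potential $W\geq0$: an entire solution with bounded gradient either satisfies Modica's inequality $|\nabla u|^2\leq 2W(u)$ or is one-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

We consider classical solutions of the semilinear equation
\begin{equation}\label{Eq:Main}
\Delta u=W'(u)\quad\text{in }\R^n,
\end{equation}
where $n\geq2$ and $W\in C^2(\R)$. Our interest is in those solutions which are unbounded.

The motivating case is that of a periodic potential $W$, the model being the elliptic sine-Gordon equation
\begin{equation}\label{Eq:SineGordon}
\Delta u=\sin u\quad\text{in }\R^n .
\end{equation}
Normalize $\min W=0$. For each $\kappa>0$ and each unit vector $e$ there are one-dimensional solutions
\begin{equation}\label{Eq:Planar}
u(x)=U(e\cdot x),\qquad U'=\sqrt{2(W(U)+\kappa)} .
\end{equation}
They pass through all the wells of $W$ and stay at bounded distance from a nonzero linear function. They are the simplest examples in the theory of Moser \cite{Moser} and Bangert \cite{Bangert}, which describes the minimizers without self-intersections of integrals $\int F(x,u,\nabla u)\,dx$ with $F$ periodic in $x$ and in $u$.

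The Liouville problem in this setting asks whether every entire solution of linear growth stays at bounded distance from a linear function. For linear equations with periodic coefficients, Avellaneda and Lin \cite{AvellanedaLin} classified all solutions of polynomial growth. Moser and Struwe \cite{MoserStruwe} then solved the problem for nonlinear integrands $F(x,\nabla u)$ which do not depend on $u$. In that case the difference of two solutions satisfies a uniformly elliptic equation with no term of order zero, and the Harnack inequality applies to it. This structure is lost when $F$ depends periodically on $u$. For instance, the linearization of \eqref{Eq:SineGordon} is $\Delta-\cos u$, which in general has no maximum principle.

To our knowledge, the problem has remained open even for \eqref{Eq:SineGordon}. The available symmetry results for unbounded solutions need further hypotheses, such as minimality, stability or monotonicity, and often a low dimension; see \cite{FarinaSciunziValdinoci,FarinaValdinoci,JungingerValdinoci}. In the plane, the absence of critical points can also be used \cite{HamelNadirashvili}.

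Our first theorem solves the problem for \eqref{Eq:Main}, in every dimension, and describes all solutions of polynomial growth.

\begin{theorem}\label{Th:Periodic}
Let $n\geq2$ and let $W\in C^2(\R)$ be periodic, with $\min W=0$. Let $u$ be a solution of \eqref{Eq:Main} with at most polynomial growth. Then exactly one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $u$ is bounded;
\item $u$ is of the form \eqref{Eq:Planar} for some $\kappa>0$ and some unit vector $e$;
\item $u=h+o(|x|^d)$ as $|x|\to\infty$, where $h$ is a nonzero homogeneous harmonic polynomial of degree $d\geq2$.
\end{enumerate}
\end{theorem}

Hence an unbounded solution with $u=o(|x|^2)$ is one-dimensional, and every solution of at most linear growth is at bounded distance from a linear function. The quadratic threshold cannot be improved, since case (iii) occurs for every periodic $W$ and every $d\geq2$ (Proposition~\ref{Prop:Examples}). We do not treat integrands that also depend on $x$.

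Theorem~\ref{Th:Periodic} is deduced from two results in which periodicity plays no role. The first one concerns the \emph{discrepancy}
\[
Q=\tfrac12|\nabla u|^2-W(u).
\]
Modica \cite{Modica} proved that $Q\leq0$ if $W\geq0$ and $u$ is a \emph{bounded} solution of \eqref{Eq:Main}; see also Caffarelli, Garofalo and Seg\`ala \cite{CaffarelliGarofaloSegala}. The inequality fails for the solutions \eqref{Eq:Planar}, which have $Q\equiv\kappa$. We show that there are no other Lipschitz counterexamples.

\begin{theorem}\label{Th:Modica}
Let $n\geq2$ and let $W\in C^2(\R)$ be nonnegative. Let $u$ be a solution of \eqref{Eq:Main} with $\nabla u\in L^\infty(\R^n)$. Then either
\[
\tfrac12|\nabla u|^2\leq W(u)\quad\text{in }\R^n,
\]
or $u$ is of the form \eqref{Eq:Planar} for some $\kappa>0$ and some unit vector $e$.
\end{theorem}

The second result provides the gradient bound.

\begin{theorem}\label{Th:Growth}
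Let $n\geq2$ and let $W\in C^2(\R)$ be bounded. Let $u$ be a solution of \eqref{Eq:Main} with at most polynomial growth. Then either $\nabla u\in L^\infty(\R^n)$, or $u=h+o(|x|^d)$ for a nonzero homogeneous harmonic polynomial $h$ of degree $d\geq2$.
\end{theorem}

Let us describe the proof of Theorem~\ref{Th:Modica}, which has two parts. Suppose that $\sup Q>0$. Where $Q$ is close to its supremum, the gradient of $u$ is bounded away from zero, and a function of $Q$ satisfies a uniformly elliptic differential inequality. By the weak Harnack inequality, both $Q$ and the direction of $\nabla u$ are then almost constant on most of every large ball. This use of the supremum of a gradient quantity is familiar from degenerate elliptic equations \cite{DiBenedetto} and from the work of De~Silva and Savin \cite{DeSilvaSavin} on two-phase free boundary problems.

On the rest of the ball, however, $u$ could have critical points and its level sets could fold. The second part is an improvement of flatness that rules this out. We write $B_R$ for the ball of radius $R$ centered at the origin, and
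\[
[F]_R=\Big(\fint_{B_R}|F|^2\,dx\Big)^{1/2},\qquad \kappa(R)=\sup_{B_R}Q .
\]
If $W+\kappa(R)>0$ on $\R$, we let $Z_R$ be a primitive of $(2W+2\kappa(R))^{-1/2}$ and define the \emph{excess}
\[
E(R)=\frac1R\,\min_{|e|=1,\ c\in\R}\big[Z_R(u)-e\cdot x-c\big]_R .
\]
It vanishes exactly when $u$ has the form \eqref{Eq:Planar} in $B_R$, with $\kappa=\kappa(R)$.

\begin{proposition}\label{Prop:Flatness}
Given $n\geq2$ and $\Lambda\geq1$, there exist constants $\eps_0>0$, $\theta\in(0,1/8)$ and $C_0$, depending only on $n$ and $\Lambda$, with the following property. Let $W\in C^2(\R)$ and let $\Delta u=W'(u)$ in $B_R$. Assume that, for some $m>0$,
\begin{equation}\label{Eq:Nondegenerate}
\Lambda^{-1}m\leq 2\big(W(t)+\kappa(R)\big)\leq\Lambda m\quad\text{for all }t\in\R,
\end{equation}
and that $E(R)\leq\eps_0$. Then
\[
0\leq\kappa(R)-\kappa(\theta R)\leq C_0\,mE(R)\qquad\text{and}\qquad E(\theta R)\leq\tfrac12E(R).
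\]
\end{proposition}

It is essential that the constants do not involve $W'$ or $W''$, since rescaling from a large ball produces rapidly oscillating potentials. The basic estimate behind the proposition comes from multiplying the equation by
\[
\big(Z_R(u)-e\cdot x-c\big)\,\eta^2\,\partial_eu,
\]
where $\eta$ is a cut-off function. Because this test function is a derivative of the solution times a weight, $W'$ disappears after an integration by parts. Because $\kappa(R)$ is the supremum of $Q$, the leading terms have a sign. Related Caccioppoli inequalities for a single Allen--Cahn layer appear in Wang's proof \cite{Wang} of Savin's theorem. Here the layers fill the whole ball, and the linearized problem is that of a laminated medium, as studied in \cite{ChipotKinderlehrerVergara}.

\begin{remark}
The bounded solutions in case (i) of Theorem~\ref{Th:Periodic} behave very differently. Their symmetry is the subject of De Giorgi's conjecture, and requires both additional hypotheses and a restriction on the dimension. For the Allen--Cahn equation, minimizers are one-dimensional when $n\leq7$ \cite{Savin}, whereas there are nonplanar monotone solutions when $n\geq9$ \cite{delPinoKowalczykWei}. Stable solutions have recently been classified for $n=3$ in \cite{ChanEtAl,LiuEtAl}, and for $n\leq7$ in the preprint \cite{OpenAI}. We use none of these results. By Theorem~\ref{Th:Periodic}, for a periodic potential any such symmetry statement about bounded solutions extends at once to solutions with $u=o(|x|^2)$.
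\end{remark}

Section~\ref{Sec:Identities} collects the identities and the linear theory that we need. Section~\ref{Sec:Preliminary} contains three estimates, which are combined in Section~\ref{Sec:Flatness} to prove Proposition~\ref{Prop:Flatness}. We prove Theorem~\ref{Th:Growth} in Section~\ref{Sec:Growth}, and Theorems~\ref{Th:Modica} and~\ref{Th:Periodic} in Section~\ref{Sec:MainProof}. The examples for case (iii) are constructed in Appendix~\ref{Sec:Examples}.

\section{The discrepancy and the stress-energy tensor}\label{Sec:Identities}

Let $\Delta u=W'(u)$ in an open set. Since $W'(u)\in C^1$, we have $u\in W^{3,q}_{\rm loc}$ for all $q<\infty$, which justifies the computations below. We write $x=(x',x_n)$, use $\nabla'$ and $\Delta'$ for derivatives in $x'$, and set
\[
g=|\nabla u|,\qquad \nu=\nabla u/g,\qquad H=\div\nu ,
\]
the last two being defined on $\{g>0\}$.

The following lemma is the computation of \cite{Modica} written in divergence form. It retains the curvature term $|\nabla\nu|^2$ of Sternberg and Zumbrun \cite{SternbergZumbrun}.

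\begin{lemma}\label{Lemma:Identity}
On $\{g>0\}$ we have
\begin{equation}\label{Eq:NormalDerivative}
\nu\cdot\nabla Q=-g^2H .
\end{equation}
Moreover, if $\varphi$ is locally Lipschitz and $\varphi(Q)$ vanishes in a neighborhood of $\{g=0\}$, then, in the weak sense,
\begin{equation}\label{Eq:Identity}
\div\big(\varphi(Q)g^{-2}\nabla Q\big)=\varphi(Q)|\nabla\nu|^2+\big(\varphi'(Q)-g^{-2}\varphi(Q)\big)g^{-2}|\nabla Q|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The Jacobian matrix of $\nu$ is $\nabla\nu=g^{-1}(I-\nu\otimes\nu)D^2u$. Let $N=(\nu\cdot\nabla)\nu$, which is orthogonal to $\nu$. By the equation, $\nabla Q=D^2u\,\nabla u-\Delta u\,\nabla u$, that is,
\[
g^{-2}\nabla Q=N-H\nu .
\]
This gives \eqref{Eq:NormalDerivative}, and also $g^{-4}|\nabla Q|^2=|N|^2+H^2$. The symmetry of $D^2u$ gives $\sum_{i,j}\partial_i\nu_j\,\partial_j\nu_i=|\nabla\nu|^2-|N|^2$. Therefore
\[
\div(g^{-2}\nabla Q)=\sum_{i,j}\partial_i\nu_j\,\partial_j\nu_i-H^2=|\nabla\nu|^2-g^{-4}|\nabla Q|^2,
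\]
and \eqref{Eq:Identity} follows from the product rule.
\end{proof}

We also use the last column of the stress-energy tensor,
\begin{equation}\label{Eq:Stress}
J=\big(\tfrac12g^2+W(u)\big)e_n-\partial_nu\,\nabla u .
\end{equation}
It satisfies $\div J=(W'(u)-\Delta u)\,\partial_nu=0$.

Finally, we recall two facts from the De Giorgi--Nash--Moser theory; see \cite[Chapter~4]{HanLin}. Let $\mathcal L$ be a uniformly elliptic operator in divergence form, with bounded measurable coefficients and no lower order terms. If $\mathcal Lw\geq0$ in $B_{2r}$, then
\begin{equation}\label{Eq:LocalMax}
\sup_{B_r}w\leq C\fint_{B_{2r}}w_+ .
\end{equation}
If $w\geq0$ and $\mathcal Lw\leq0$ in $B_1$, and $q=1+1/n$, then
\begin{equation}\label{Eq:WeakHarnack}
\|w\|_{L^q(B_{15/16})}\leq C\inf_{B_{1/2}}w .
\end{equation}
The constants depend only on $n$ and on the ellipticity bounds.

\section{Preliminary results: estimates independent of $W'$}\label{Sec:Preliminary}

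We first state the three estimates needed for Proposition~\ref{Prop:Flatness}, and prove them afterwards. In this section and the next, $C$ denotes constants depending only on $n$ and $\Lambda$.

The first two estimates concern solutions such that
\begin{equation}\label{Eq:Setting}
\Delta u=W'(u),\qquad Q\leq0,\qquad 2W(u)\geq\Lambda^{-1},\qquad g^2\leq\Lambda\qquad\text{in }B_1,
\end{equation}
with $\Lambda\geq1$. For them we write
\[
P=-Q\geq0,\qquad \tau=\frac1{4\Lambda},\qquad \Psi=\int_0^P(1-t/\tau)_+\,dt .
\]
Thus $\Psi$ is a truncation of $P$, and
\begin{equation}\label{Eq:Truncation}
0\leq P-\Psi\leq \frac{P^2}{2\tau},\qquad\qquad g^2=2W(u)-2P\geq2\tau\quad\text{on }\{P\leq\tau\}.
\end{equation}

\begin{lemma}\label{Lemma:Supersolution}
Assume \eqref{Eq:Setting}. Then $\div(b\nabla\Psi)\leq0$ in $B_1$ for some function $b$ with $\Lambda^{-1}\leq b\leq2\Lambda$, and
\begin{equation}\label{Eq:Supersolution}
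\|\Psi\|_{W^{1,1}(B_{3/4})}+\int_{B_{3/4}\cap\{P<\tau/2\}}\big(|\nabla P|^2+|\nabla\nu|^2\big)\leq C\inf_{B_{1/2}}P .
\end{equation}
\end{lemma}

The second estimate deals with solutions at distance $\eps$ from a one-dimensional one. It gives compactness at order $\eps$, and shows that quadratic terms are $o(\eps)$.

\begin{lemma}\label{Lemma:Flat}
Assume \eqref{Eq:Setting} and $\Lambda^{-1}\leq2W\leq\Lambda$ on $\R$. Let $Z$ be a primitive of $(2W)^{-1/2}$, let $z=Z(u)$ and $v=z-x_n$, and suppose that $\eps:=[v]_1\leq1$. Then
\begin{equation}\label{Eq:Compactness}
\|v\|_{W^{1,1}(B_{3/4})}+\|v\|_{L^{2n/(n-1)}(B_{3/4})}+\|\Psi\|_{W^{1,1}(B_{3/4})}\leq C\eps .
\end{equation}
Moreover, for every $\delta\in(0,\tau/4)$,
\begin{equation}\label{Eq:Quadratic}
\int_{B_{3/4}}\big(|\nabla v|^2+P^2\big)\leq C\delta\eps+C_\delta\,\eps^{n/(n-1)},
\end{equation}
where $C_\delta$ depends only on $n$, $\Lambda$ and $\delta$.
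\end{lemma}

The third one is the regularity of linear laminates \cite{ChipotKinderlehrerVergara}. We include a proof for the class of weak solutions that will arise.

\begin{lemma}\label{Lemma:Laminate}
Let $\alpha,\beta:\R\to[\Lambda^{-1},\Lambda]$ be measurable. Let $V\in L^2(B_{3/4})$ and $\Pi\in L^1(B_{3/4})$ satisfy $\|V\|^2_{L^2(B_{3/4})}\leq|B_1|$ and, in the sense of distributions,
\begin{equation}\label{Eq:Laminate}
\partial_nV=-\beta(x_n)\Pi,\qquad \partial_n\Pi=\Delta'\big(\alpha(x_n)V\big).
\end{equation}
Then $V$ and $\Pi$ are Lipschitz in $B_{1/4}$, with $|\Pi|+|\nabla\Pi|\leq C$ there, and there exists $\xi\in\R^{n-1}$ such that
\begin{equation}\label{Eq:Expansion}
\Big|V(x)-V(0)-\xi\cdot x'+\Pi(0)\int_0^{x_n}\beta\Big|\leq C|x|^2\quad\text{in }B_{1/4}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lemma:Supersolution}]
Take $\varphi(Q)=(1+Q/\tau)_+$ in \eqref{Eq:Identity}, which is allowed by \eqref{Eq:Truncation}, and let $b=1/\max\{g^2,2\tau\}$. Then $\varphi(Q)g^{-2}\nabla Q=-b\nabla\Psi$. On $\{P<\tau\}$ we have $\varphi'-g^{-2}\varphi\geq1/(2\tau)=2\Lambda$ and $g^{-2}\geq\Lambda^{-1}$. Hence
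\begin{equation}\label{Eq:SuperInequality}
-\div(b\nabla\Psi)\geq\tfrac12\big(|\nabla P|^2+|\nabla\nu|^2\big)\mathbf 1_{\{P<\tau/2\}} .
\end{equation}
Let $q=1+1/n$ and $w=\Psi+\sigma$, with $\sigma>0$. Testing \eqref{Eq:SuperInequality} with $\eta^2w^{1-q}$, for a cut-off function $\eta$, we obtain
\[
\int_{B_{7/8}}w^{-q}|\nabla w|^2\leq C\int_{B_{15/16}}w^{2-q}.
\]
By the Cauchy--Schwarz inequality and \eqref{Eq:WeakHarnack},
\[
\int_{B_{7/8}}|\nabla w|\leq C\Big(\int_{B_{15/16}}w^{2-q}\Big)^{1/2}\Big(\int_{B_{15/16}}w^{q}\Big)^{1/2}\leq C\inf_{B_{1/2}}w .
\]
We let $\sigma\to0$ and use \eqref{Eq:WeakHarnack} once more, together with $\Psi\leq P$, to get $\|\Psi\|_{W^{1,1}(B_{7/8})}\leq C\inf_{B_{1/2}}P$. The second term in \eqref{Eq:Supersolution} is at most $C\int_{B_{7/8}}|\nabla\Psi|$, as one sees by testing \eqref{Eq:SuperInequality} with a cut-off function.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:Flat}]
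Define $a=2W\circ Z^{-1}:\R\to[\Lambda^{-1},\Lambda]$, and write $z_j=\partial_jz$. Then
\begin{equation}\label{Eq:Phase}
\nabla u=\sqrt{a(z)}\,\nabla z,\qquad P=\tfrac12a(z)\big(1-|\nabla z|^2\big).
\end{equation}
In particular,
\begin{equation}\label{Eq:Signs}
|\nabla z|\leq1,\qquad -\partial_nv=1-z_n\geq0,\qquad P\leq\Lambda(1-z_n).
\end{equation}

\textbf{Step 1.} We prove \eqref{Eq:Compactness}. The components of the field \eqref{Eq:Stress} are
\begin{equation}\label{Eq:Components}
J_j=-a(z)z_nz_j\quad(j<n),\qquad J_n=P+a(z)|\nabla'z|^2 .
\end{equation}
Consequently
\[
\mathcal D:=-J\cdot\nabla v=a(z)|\nabla'z|^2+P(1-z_n),
\]
and \eqref{Eq:Signs} yields $|J|^2\leq C\mathcal D$. Since $\div J=0$, we have $\int\mathcal D\eta^2=2\int v\eta\,J\cdot\nabla\eta$ for every $\eta\in C_c^\infty(B_1)$. Thus $\int\mathcal D\eta^2\leq C\int v^2|\nabla\eta|^2$, and
\begin{equation}\label{Eq:Caccioppoli}
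\int_{B_{3/4}}\big(|\nabla'v|^2+P^2\big)\leq C\eps^2 .
\end{equation}
For the derivative in $x_n$ we use its sign. If $\eta\geq0$, then
\[
\int|\partial_nv|\,\eta=\int v\,\partial_n\eta,\qquad\int\big|\partial_n(v|v|)\big|\,\eta=\int v|v|\,\partial_n\eta .
\]
Together with \eqref{Eq:Caccioppoli}, this gives
\[
\|v\|_{W^{1,1}(B_{3/4})}\leq C\eps,\qquad \big\|v|v|\big\|_{W^{1,1}(B_{3/4})}\leq C\eps^2 .
\]
The Sobolev inequality now bounds $v$ in $L^{2n/(n-1)}(B_{3/4})$. By \eqref{Eq:Signs} we also have $\inf_{B_{1/2}}P\leq C\eps$, so that the bound for $\Psi$ follows from Lemma~\ref{Lemma:Supersolution}.

\textbf{Step 2.} In view of \eqref{Eq:Caccioppoli}, to prove \eqref{Eq:Quadratic} it remains to estimate $\int(1-z_n)^2$. Step 1 does not control this integral at the required order, because $\mathcal D$ also vanishes when $\nabla z=-e_n$. Let $\ell(t)=\min\{1,(t/\delta-1)_+\}$ and
\[
\chi=\max\big\{\ell(P),\,\ell(1-\nu_n)\big\},
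\]
with the understanding that $\chi=1$ wherever $P\geq2\delta$. By \eqref{Eq:Truncation}, this set is a neighborhood of $\{g=0\}$. Hence $\chi$ is locally Lipschitz, and Lemma~\ref{Lemma:Supersolution} gives
\[
\int_{B_{3/4}}|\nabla\chi|^2\leq C\delta^{-2}\eps .
\]
From $z_n=|\nabla z|\nu_n$ and \eqref{Eq:Phase} we get, on $\{g>0\}$,
\begin{equation}\label{Eq:Comparison}
\tfrac12(1-\nu_n)\leq1-z_n\leq 1-\nu_n+2\Lambda P .
\end{equation}
By the first inequality and \eqref{Eq:Signs}, we have $1-z_n\geq\delta/(2\Lambda)$ on $\{\chi>0\}$. So this set has measure at most $C\eps/\delta$ in $B_{3/4}$. We apply the Sobolev inequality to $\chi^2$ and find
\[
\big|\{\chi=1\}\cap B_{3/4}\big|^{(n-1)/n}\leq C\int_{B_{3/4}}\big(\chi^2+\chi|\nabla\chi|\big)\leq C_\delta\,\eps .
\]
On $\{\chi<1\}$, the second inequality in \eqref{Eq:Comparison} gives $1-z_n\leq C\delta$. Therefore
\[
\int_{B_{3/4}}(1-z_n)^2\leq C\delta\int_{B_{3/4}}(1-z_n)+4\big|\{\chi=1\}\cap B_{3/4}\big|\leq C\delta\eps+C_\delta\,\eps^{n/(n-1)} .\qedhere
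\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:Laminate}]
Let $K_r=\{|x'|<r,\ |x_n|<r\}$, so that $\overline{K_{1/2}}\subset B_{3/4}$. The system \eqref{Eq:Laminate} is preserved by mollification in $x'$. It is thus enough to prove the estimates for the mollified functions, with uniform constants. By \eqref{Eq:Laminate}, these functions and all their derivatives in $x'$ are absolutely continuous in $x_n$ and bounded in $K_{1/2}$, and hence Lipschitz there. So $V$ and its derivatives in $x'$ are weak solutions of the uniformly elliptic equation
\[
\sum_{j<n}\partial_j(\alpha\,\partial_jV)+\partial_n(\beta^{-1}\partial_nV)=0 .
\]
By the Caccioppoli inequality and \eqref{Eq:LocalMax}, $V$ and its derivatives in $x'$ of order at most three are bounded by $C$ in $K_{1/4}$.

The second equation in \eqref{Eq:Laminate} then gives $|\partial_n\Pi|+|\partial_n\nabla'\Pi|\leq C$ in $K_{1/4}$. The first one shows that the integrals of $\beta\Pi$ and of $\beta\nabla'\Pi$ over each vertical segment of $K_{1/4}$ are bounded by $C$. These two facts imply $|\Pi|+|\nabla\Pi|\leq C$ in $K_{1/4}$. Finally,
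\[
V(x)=V(x',0)-\int_0^{x_n}\beta(t)\Pi(x',t)\,dt ,
\]
and Taylor's formula in $x'$ gives \eqref{Eq:Expansion} with $\xi=\nabla'V(0)$.
\end{proof}

\section{Improvement of flatness. Proof of Proposition~\ref{Prop:Flatness}}\label{Sec:Flatness}

\begin{proof}[Proof of Proposition~\ref{Prop:Flatness}]
If $E(R)=0$, then $Q$ is constant in $B_R$ and both conclusions are clear. In general, we replace $u$ and $W$ by
\[
\frac{u(Rx)}{R\sqrt m}\qquad\text{and}\qquad\frac{W(R\sqrt m\,t)+\kappa(R)}m .
\]
This preserves the equation and the excess, and reduces the proof to the case $R=m=1$ and $\kappa(1)=0$. Then $\Lambda^{-1}\leq2W\leq\Lambda$, and \eqref{Eq:Setting} holds.

The constants $\theta$ and $C_0$ will be fixed below in terms of $n$ and $\Lambda$. Suppose that no $\eps_0$ works for them. Then there are potentials $W_k$ and solutions $u_k$, with excess $\eps_k=E_k(1)\to0$ and $\eps_k>0$, for which the conclusion fails. After a rotation and a suitable choice of primitive, the functions $v_k=z_k-x_n$ of Lemma~\ref{Lemma:Flat} satisfy $[v_k]_1=\eps_k$. We use the notation of that lemma and of its proof, with an index $k$, and pass to subsequences without mention.

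\textbf{Step 1: compactness.} By \eqref{Eq:Compactness} and Rellich's theorem, $v_k/\eps_k$ and $\Psi_k/\eps_k$ converge in $L^1(B_{3/4})$ to some functions $V$ and $\Pi$. The bound in $L^{2n/(n-1)}$ makes the first convergence strong in $L^2$. Letting $k\to\infty$ and then $\delta\to0$ in \eqref{Eq:Quadratic}, and using \eqref{Eq:Truncation}, we get
\begin{equation}\label{Eq:Limits}
\frac{v_k}{\eps_k}\to V\ \text{ in }L^2(B_{3/4}),\qquad\frac{P_k}{\eps_k}\to\Pi,\quad\frac{|\nabla v_k|^2}{\eps_k}\to0\ \text{ in }L^1(B_{3/4}).
\end{equation}
Moreover, $v_k\to0$ uniformly, since $|\nabla v_k|\leq2$.

Let $\alpha$ and $\beta$ be the weak-$*$ limits in $L^\infty(\R)$ of $a_k$ and of $1/a_k$. The primitives
\[
A_k(t)=\int_0^ta_k,\qquad\Gamma_k(t)=\int_0^t\frac1{a_k}
\]
converge locally uniformly to those of $\alpha$ and $\beta$. For $s\in[0,1]$,
\[
a_k(x_n+sv_k)=\partial_n\big(A_k(x_n+sv_k)\big)-s\,a_k(x_n+sv_k)\,\partial_nv_k ,
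\]
and the last term tends to zero in $L^1(B_{3/4})$. The same argument applies to $1/a_k$. Hence, weakly-$*$ in $L^\infty(B_{3/4})$,
\begin{equation}\label{Eq:WeakLimits}
a_k(x_n+sv_k)\rightharpoonup\alpha(x_n),\qquad 1/a_k(x_n+sv_k)\rightharpoonup\beta(x_n).
\end{equation}

\textbf{Step 2: the limit system.} From \eqref{Eq:Phase} we obtain the identity
\[
-\partial_nv_k=\frac{P_k}{a_k(z_k)}+\frac12|\nabla v_k|^2 .
\]
We divide by $\eps_k$ and use \eqref{Eq:Limits} and \eqref{Eq:WeakLimits} to get $\partial_nV=-\beta\Pi$. Next, let
\[
w_k=A_k(z_k)-A_k(x_n)=v_k\int_0^1a_k(x_n+sv_k)\,ds ,
\]
so that $w_k/\eps_k\rightharpoonup\alpha V$ in $L^2(B_{3/4})$. By \eqref{Eq:Components}, the divergence-free field $J$ associated with $u_k$ satisfies
\[
\big|J-(-\nabla'w_k,\,P_k)\big|\leq C|\nabla v_k|^2 .
\]
Dividing by $\eps_k$ and passing to the limit, we get $\partial_n\Pi=\Delta'(\alpha V)$. Thus Lemma~\ref{Lemma:Laminate} applies to $V$ and $\Pi$.

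\textbf{Step 3: the new value of $\kappa$.} Let $p_k=\inf_{B_\theta}P_k=-\kappa_k(\theta)\geq0$. Since $p_k$ is at most the mean of $P_k$ on $B_\theta$, we have $\limsup_kp_k/\eps_k\leq\Pi(0)+C\theta$. For the lower bound, we apply \eqref{Eq:LocalMax} to the subsolution $\Pi(0)-\Psi_k/\eps_k$ and recall that $\Psi_k\leq P_k$. This gives
\[
\limsup_{k\to\infty}\Big(\Pi(0)-\frac{p_k}{\eps_k}\Big)\leq C\fint_{B_{2\theta}}|\Pi(0)-\Pi|\leq C\theta .
\]
Therefore
\begin{equation}\label{Eq:NewKappa}
p_k/\eps_k\to p,\qquad\text{with}\quad|p-\Pi(0)|\leq C\theta .
\end{equation}
As $|\Pi(0)|\leq C$, we can fix $C_0=C_0(n,\Lambda)$ such that $p<C_0$. The first conclusion of the proposition then holds for large $k$.

\textbf{Step 4: the new excess.} Up to an additive constant, the function $Z_\theta(u_k)$ equals
\[
\widehat z_k=\int_0^{z_k}\Big(1-\frac{2p_k}{a_k(t)}\Big)^{-1/2}dt=z_k+p_k\Gamma_k(z_k)+O(\eps_k^2).
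\]
With $\xi$ as in \eqref{Eq:Expansion}, let $\widehat e_k$ be the unit vector in the direction of $(\eps_k\xi,1)$. Then $\widehat e_k=(\eps_k\xi,1)+O(\eps_k^2)$, and
\[
\frac{\widehat z_k-\widehat e_k\cdot x}{\eps_k}-V(0)\longrightarrow V-V(0)-\xi\cdot x'+p\int_0^{x_n}\beta\qquad\text{in }L^2(B_\theta).
\]
By \eqref{Eq:Expansion} and \eqref{Eq:NewKappa}, the limit is bounded in $B_\theta$ by $C_1\theta^2$, with $C_1=C_1(n,\Lambda)$. Hence $\limsup_kE_k(\theta)/\eps_k\leq C_1\theta$. We fix $\theta<1/8$ with $C_1\theta<1/2$. Both conclusions then hold for large $k$, which is a contradiction.
\end{proof}

We will use the proposition in its iterated form.

\begin{corollary}\label{Cor:Iteration}
Given $n\geq2$ and $\Lambda\geq1$, there exist $\eps_1>0$, $\theta\in(0,1)$ and $C$ such that the following holds. If $\Delta u=W'(u)$ in $B_R$, condition \eqref{Eq:Nondegenerate} is satisfied, and $E(R)\leq\eps_1$, then
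\[
E(\theta^kR)\leq2^{-k}E(R)\quad\text{for all }k\geq0,\qquad\text{and}\qquad\kappa(R)-Q(0)\leq CmE(R).
\]
\end{corollary}

\begin{proof}
Take the constants of Proposition~\ref{Prop:Flatness} corresponding to $2\Lambda$, and set $\eps_1=\min\{\eps_0,(8C_0\Lambda)^{-1}\}$. If the proposition has been applied at the radii $R,\dots,\theta^{k-1}R$, then $E(\theta^kR)\leq2^{-k}E(R)$ and
\[
0\leq\kappa(R)-\kappa(\theta^kR)\leq2C_0mE(R)\leq\frac m{4\Lambda}.
\]
So \eqref{Eq:Nondegenerate} holds at the radius $\theta^kR$, with $2\Lambda$ in place of $\Lambda$, and the induction continues. Finally, $\kappa(\theta^kR)\to Q(0)$.
\end{proof}

\section{Harmonic approximation. Proof of Theorem~\ref{Th:Growth}}\label{Sec:Growth}

In this section $u$ solves \eqref{Eq:Main} and $W$ is bounded. After adding a constant to $W$ and multiplying $u$ by a constant, we may assume that $0\leq W\leq1$. We set
\[
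S(R)=1+\sup_{B_R}g,
\]
and denote by $h_R$ the harmonic function in $B_R$ that agrees with $u$ on $\partial B_R$.

The next lemma says that a solution with large gradient is almost harmonic. Its last part is a Lipschitz bound independent of the size of $W'$, in the spirit of Caffarelli's estimate \cite{Caffarelli} for singular perturbation problems.

\begin{lemma}\label{Lemma:Harmonic}
There is a constant $C=C(n)$ such that, for all $R>0$ and $t\geq0$,
\begin{gather}
S(R)\leq t+C\fint_{B_{2R}}(g-t)_++C\sqrt{S(R)},\label{Eq:SupBound}\\
[\nabla(u-h_R)]_R\leq C\sqrt{S(2R)},\label{Eq:HarmonicApprox}\\
S(R)\leq C\big(1+R^{-1}\osc_{B_{2R}}u\big).\label{Eq:Lipschitz}
\end{gather}
\end{lemma}

\begin{proof}
On $\{Q>1\}$ we have $2Q\leq g^2\leq4Q$. On this set we define
\[
\varphi(Q)=\sqrt Q-1,\qquad G=2\sqrt Q-2-\log Q,\qquad b=Q/g^2 ,
\]
and elsewhere we put $\varphi=G=0$ and $b=1/2$. Then $1/4\leq b\leq1/2$, $\varphi(Q)g^{-2}\nabla Q=b\nabla G$, and $\varphi'-g^{-2}\varphi\geq0$. By \eqref{Eq:Identity},
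\begin{equation}\label{Eq:Subsolution}
\div(b\nabla G)\geq|\nabla\nu|^2\,\mathbf 1_{\{Q\geq4\}} .
\end{equation}
Since $g^2/2-1\leq Q\leq g^2/2$, we have $0\leq\sqrt2\,g-G\leq C\sqrt{1+g}$. Hence \eqref{Eq:LocalMax}, applied to $G-\sqrt2\,t$, gives \eqref{Eq:SupBound}. For $t=0$, Young's inequality turns it into
\begin{equation}\label{Eq:SupMean}
S(R)\leq C\big(1+[\nabla u]_{2R}\big).
\end{equation}

We now test \eqref{Eq:Subsolution} with a cut-off function and use the Caccioppoli inequality for the nonnegative subsolution $G$. This gives
\begin{equation}\label{Eq:Curvature}
\int_{B_R\cap\{Q\geq4\}}|\nabla\nu|^2\leq\frac CR\int_{B_{3R/2}}|\nabla G|\leq CR^{n-2}S(2R).
\end{equation}
Fix a smooth function $\zeta$ with $\zeta(t)=0$ for $t\leq4$ and $\zeta(t)=\sqrt{2t}$ for $t\geq5$, and let $Y=\zeta(Q)\nu$. Then $|\nabla u-Y|\leq C$. By \eqref{Eq:NormalDerivative},
\[
\div Y=\big(\zeta(Q)-g^2\zeta'(Q)\big)H .
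\]
The coefficient of $H$ equals $-2W(u)/\sqrt{2Q}$ where $Q\geq5$, and so it is bounded everywhere. Thus $|\div Y|\leq C|\nabla\nu|\mathbf 1_{\{Q\geq4\}}$. We multiply the identity
\[
\Delta(u-h_R)=\div(\nabla u-Y)+\div Y
\]
by $u-h_R$ and integrate over $B_R$. The Poincar\'e inequality gives $[\nabla(u-h_R)]_R\leq C+CR\,[\div Y]_R$, and \eqref{Eq:HarmonicApprox} follows from \eqref{Eq:Curvature}.

To prove \eqref{Eq:Lipschitz}, let $K$ be the maximum of $(2R-|y|)(1+g(y))$ over $\overline{B_{2R}}$. Let $y$ be a point where it is attained, and set $r=(2R-|y|)/16$. Then $1+g\leq K/(8r)$ in $B_{8r}(y)$. We use \eqref{Eq:SupMean} and \eqref{Eq:HarmonicApprox} in balls centered at $y$, with radii $r$ and $4r$ respectively, and the interior gradient estimate for harmonic functions. We obtain
\[
\frac K{16r}\leq C\Big(1+\frac1r\osc_{B_{2R}}u+\sqrt{K/r}\Big).
\]
Since $r\leq R$, this implies $K\leq C(R+\osc_{B_{2R}}u)$, and \eqref{Eq:Lipschitz} follows.
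\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Growth}]
By \eqref{Eq:Lipschitz}, the exponent
\[
\gamma=\limsup_{R\to\infty}\frac{\log S(R)}{\log R}\geq0
\]
is finite. We treat separately the cases $\gamma>0$ and $\gamma=0$.

\textbf{Case 1: $\gamma>0$.} Here the constants may depend on $u$. Choose $\sigma\in(\gamma/2,\gamma)$ and an integer $l$ with $l-1<\sigma<l$. By \eqref{Eq:HarmonicApprox}, $[\nabla(u-h_R)]_R\leq CR^\sigma$ for $R\geq1$. For $k\geq0$, write
\[
h_{2^{k+1}}-h_{2^k}=f_k^-+f_k^+\quad\text{in }B_{2^k},
\]
where $f_k^-$ is the Taylor polynomial of degree $l$ at the origin. The gradients of homogeneous harmonic polynomials of different degrees are orthogonal in every ball $B_r$. Hence
\[
[\nabla f_k^+]_{2^j}\leq C2^{k\sigma}2^{(j-k)l}\quad(j\leq k),\qquad[\nabla f_k^-]_{2^j}\leq C2^{k\sigma}2^{(j-k)(l-1)}\quad(j\geq k).
\]
It follows that the formula
\[
\widetilde h=h_{2^j}+\sum_{k\geq j}f_k^+-\sum_{0\leq k<j}f_k^-\quad\text{in }B_{2^j},
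\]
which is consistent as $j$ varies, defines an entire harmonic function with
\[
[\nabla(u-\widetilde h)]_R\leq CR^\sigma\quad\text{for }R\geq1 .
\]
By Liouville's theorem, $\widetilde h$ is a polynomial. Let $d$ be its degree. From \eqref{Eq:SupMean} we get $S(R)\leq C(R^\sigma+R^{d-1})$. Since $\sigma<\gamma$, this forces $d-1\geq\gamma>\sigma$. In particular $d\geq2$ and $S(R)\leq CR^{d-1}$.

The functions $R^{-d}(u-\widetilde h)(Rx)$ are therefore uniformly Lipschitz in $B_1$. As $R\to\infty$, their gradients tend to zero in $L^2(B_1)$, and so do their values at the origin. Thus they tend to zero uniformly, and the second alternative of the theorem holds with $h$ the leading part of $\widetilde h$.

\textbf{Case 2: $\gamma=0$.} Assume, for a contradiction, that $S$ is unbounded. Since $S(\rho)/\rho\to0$, by maximizing this quotient on half-lines we find arbitrarily large radii $R$ such that
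\[
S(\rho)\leq(\rho/R)\,S(R)\quad\text{for all }\rho\geq R .
\]
Fix one of them, and write $M=S(R)$ and $h^k=h_{2^kR}$. By \eqref{Eq:HarmonicApprox} and interior estimates, for $k\geq2$,
\[
\sup_{B_{2R}}|D^2(h^{k+1}-h^k)|\leq C\,2^{-k/2}\frac{\sqrt M}R,\qquad\sup_{B_{2R}}|D^2h^k|\leq C\,\frac{S(2^kR)}{2^kR}.
\]
The last quantity tends to zero as $k\to\infty$. Summing over $k$, we get $|D^2h^2|\leq C\sqrt M/R$ in $B_{2R}$. So the vector $\omega=\nabla h^2(0)$ satisfies
\[
[\nabla u-\omega]_{2R}\leq C\sqrt M .
\]
This gives $|\omega|\leq M+C\sqrt M$. With \eqref{Eq:SupBound} for $t=|\omega|$, it also gives $M\leq|\omega|+C\sqrt M$.

Since $0\leq W\leq1$, we have $2(W+\kappa(R))=M^2+O(M)$ uniformly on $\R$. For large $R$, condition \eqref{Eq:Nondegenerate} thus holds with $m=M^2$ and $\Lambda=2$, and
\[
\big[\nabla Z_R(u)-\omega/|\omega|\big]_R\leq CM^{-1/2}.
\]
By the Poincar\'e inequality, $E(R)\leq CM^{-1/2}$. Corollary~\ref{Cor:Iteration} now yields
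\[
Q(0)\geq\kappa(R)-CM^{3/2}\geq\tfrac12M^2-CM^{3/2},
\]
with $C=C(n)$. This is impossible, as $M$ can be arbitrarily large.
\end{proof}

\section{Proof of the main theorems}\label{Sec:MainProof}

We can now show that a positive discrepancy at a single point forces one-dimensional symmetry.

\begin{proof}[Proof of Theorem~\ref{Th:Modica}]
Let $L=\sup g$, and assume that $\kappa:=\sup_{\R^n}Q>0$. Note that $2\kappa\leq L^2$. Set $\Lambda=\max\{1,L^2,1/\kappa\}$.

\textbf{Step 1.} We show that $Q$ and $\nu$ are almost constant in large balls. The function $u_R(x)=(u(Rx)-u(0))/R$ satisfies \eqref{Eq:Setting} with the potential $W(u(0)+Rt)+\kappa$, and the corresponding function $P$ is $P_R(x)=\kappa-Q(Rx)$. By the definition of $\kappa$,
\[
\inf_{B_{1/2}}P_R=\kappa-\kappa(R/2)\to0\quad\text{as }R\to\infty .
\]
Let $\psi$ be a Lipschitz function equal to $1$ on $[0,\tau/4]$ and to $0$ on $[\tau/2,\infty)$. Consider the bounded, locally Lipschitz vector field $X_R(x)=\psi(P_R(x))\,\nu(Rx)$. By Lemma~\ref{Lemma:Supersolution},
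\[
\Psi_R\to0\ \text{ in }W^{1,1}(B_{3/4}),\qquad\nabla X_R\to0\ \text{ in }L^2(B_{3/4}).
\]
In particular, $P_R\to0$ and $|X_R|\to1$ in measure. By the Poincar\'e inequality, there are unit vectors $e_R$ such that
\begin{equation}\label{Eq:AlmostConstant}
F_R:=\Psi_R+|X_R-e_R|\to0\quad\text{in }W^{1,1}(B_{3/4}).
\end{equation}

\textbf{Step 2.} We claim that $2(W+\kappa)\leq L^2$ on all of $\R$. Let $\rho=\sqrt\kappa/(8L)<1/8$, and consider the segments
\[
\{y+se_R:|s|\leq1/2\},\qquad y\perp e_R,\quad|y|\leq\rho .
\]
By \eqref{Eq:AlmostConstant} and Fubini's theorem, for each $R$ we can choose one of them, $I_R$, in such a way that $\sup_{I_R}F_R\to0$. Then $P_R\to0$ and $\nu(R\,\cdot)-e_R\to0$ uniformly on $I_R$.

Since $|\nabla u_R|^2\geq2\kappa-2P_R$, for large $R$ we have $e_R\cdot\nabla u_R\geq\sqrt\kappa/2$ on $I_R$. At the midpoint of $I_R$ we have $|u_R|\leq L\rho=\sqrt\kappa/8$. Hence $u_R(I_R)$ contains the interval $[-\sqrt\kappa/8,\sqrt\kappa/8]$. Given $t\in\R$, for large $R$ there is thus a point $x\in I_R$ with $u(Rx)=t$. At this point,
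\[
2(W(t)+\kappa)=|\nabla u_R(x)|^2+2P_R(x)\leq L^2+o(1).
\]
This proves the claim.

\textbf{Step 3.} For large $R$ we now have $\kappa\leq2(W+\kappa(R))\leq L^2$, so that \eqref{Eq:Nondegenerate} holds with $m=1$. The gradient of $R^{-1}Z_{R/2}(u(Rx))$ has direction $\nu(Rx)$, and the square of its length is
\[
\frac{W(u(Rx))+\kappa-P_R(x)}{W(u(Rx))+\kappa(R/2)} .
\]
In $B_{1/2}$ this quotient is at most $1$ and tends to $1$ in measure. By \eqref{Eq:AlmostConstant}, the difference between that gradient and $e_R$ tends to zero in $L^2(B_{1/2})$. The Poincar\'e inequality then shows that $E(R)\to0$ as $R\to\infty$.

Fix $r>0$ and apply Corollary~\ref{Cor:Iteration} with $R=\theta^{-k}r$ and $k$ large. We get $E(r)\leq2^{-k}\eps_1$, and therefore $E(r)=0$. It follows that $\nabla u$ does not vanish in $B_r$, and that $\nu$ and $Q$ are constant there. Since $r$ is arbitrary, $\nu$ is a constant vector $e$ and $Q\equiv\kappa$ in $\R^n$. This means that $u$ is of the form \eqref{Eq:Planar}.
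\end{proof}

The periodic case follows by combining the two general theorems.

\begin{proof}[Proof of Theorem~\ref{Th:Periodic}]
The solutions \eqref{Eq:Planar} have exactly linear growth, so the three alternatives exclude each other. Suppose that (iii) does not hold. Then $\nabla u$ is bounded by Theorem~\ref{Th:Growth}. By Theorem~\ref{Th:Modica}, either (ii) holds or $|\nabla u|^2\leq2W(u)$ in $\R^n$.

In the latter case we argue as in \cite{Modica}. Suppose that $u$ takes a value $t_0$ with $W(t_0)=0$. Since $W(t)\leq C(t-t_0)^2$, we have $|\nabla u|\leq C|u-t_0|$, and Gronwall's lemma gives $u\equiv t_0$. Otherwise, the range of $u$ is an interval that avoids the nonempty periodic set $\{W=0\}$. In both situations $u$ is bounded.
\end{proof}

\appendix

\section{Entire solutions with superlinear growth}\label{Sec:Examples}

The following construction shows that every degree $d\geq2$ occurs in Theorem~\ref{Th:Periodic}. It suffices to work in the plane, since further variables can be added trivially.

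\begin{proposition}\label{Prop:Examples}
Let $W\in C^2(\R)$ be periodic, let $d\geq2$ be an integer, and let $h(x)=\operatorname{Re}(x_1+ix_2)^d$. Then there is a solution of $\Delta u=W'(u)$ in $\R^2$ such that $u=h+o(|x|^d)$.
\end{proposition}

\begin{proof}
We may assume that $0\leq W\leq1$. Let $u_k$ minimize $\int(\frac12|\nabla u|^2+W(u))$ among the functions in $h+H_0^1(B_{2^k})$ which are invariant under the rotation of angle $2\pi/d$. Averaging test functions over the rotations, we see that $u_k$ solves the equation in $B_{2^k}$.

For $0\leq j\leq k$, let $h^j$ be the harmonic replacement of $u_k$ in $B_{2^j}$. It has the same symmetry, and $h^k=h$. By minimality, $[\nabla(u_k-h^j)]_{2^j}\leq\sqrt2$. The symmetry forces $\nabla h^j(0)=0$, and hence
\[
[\nabla(h^{i+1}-h^i)]_{2^j}\leq2^{j-i}[\nabla(h^{i+1}-h^i)]_{2^i}\leq C2^{j-i}\quad\text{for }j\leq i<k .
\]
Summing over $i$, we get $[\nabla(u_k-h)]_{2^j}\leq C$, with $C$ independent of $j$ and $k$.

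We subtract from $u_k$ a multiple of the period of $W$, so that its mean over $B_1$ stays bounded. Since $W'$ and $W''$ are bounded, a subsequence converges in $C^2_{\rm loc}$ to an entire solution $u$ with $[\nabla(u-h)]_R\leq C$ for all $R\geq1$. By \eqref{Eq:SupMean}, $S(R)\leq CR^{d-1}$. The argument at the end of Case 1 in the proof of Theorem~\ref{Th:Growth} then gives $u=h+o(|x|^d)$.
\end{proof}

\end{document}
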